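# Sharp growth, character bounds and cutoff in finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A,B$ be subsets of a finite simple group $G$, with $|A|=|G|^{o(1)}$ and $|B|=|G|^b$. We prove that some conjugate of $A$ satisfies $|A^gB|\ge |B||A|^{\kappa(1-b)-o(1)}$, where $\kappa=1$ for groups of Lie type and $\kappa=1/2$ for alternating groups. Both constants are optimal. This settles two conjectures of Gill, Lifshitz, Pyber and Szabó. We also extend the rapid growth theorem of Liebeck, Schul and Shalev from normal subsets to arbitrary subsets. Our method gives the asymptotically optimal character bound for small conjugacy classes in groups of Lie type. As a result, every conjugacy class random walk on these groups whose mixing time diverges has cutoff.

## 1. Introduction

Simple groups are finite and nonabelian, the subsets $A,B$ are nonempty, and logarithms are natural. We write $A^g=g^{-1}Ag$, so $|A^gB|=|AgB|$.

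### Growth

Liebeck, Schul and Shalev [LSS] proved that *normal* subsets $A,B$ of a simple group $G$, of size at most $|G|^{\delta(\varepsilon)}$, satisfy $|AB|\ge(|A||B|)^{1-\varepsilon}$. Dona, Maróti and Pyber [DMP] treated the case where only one set is normal (but see Example 7.2).

The best results for arbitrary subsets come from the proof of the Liebeck–Nikolov–Shalev conjecture. Gill, Lifshitz, Pyber and Szabó [GLPS] showed that a small set satisfies $|A^gA|\ge|A|^{3/2-\varepsilon}$ for some $g$. For groups of Lie type, Lifshitz [Li] obtained $|A^gB|\ge|B||A|^{c(1-b)}$ when $|B|=|G|^b<c|G|$, with a small absolute constant $c>0$. Two conjectures are posed in [GLPS].

* **Asymmetric Growth.** For each $\delta>0$ there is $\varepsilon>0$ such that $|B|\le|G|^{1-\delta}$ implies $|A^gB|\ge|B||A|^{\varepsilon}$ for some $g$. This remained open for alternating groups.
* **Fast Growth.** For each $\varepsilon>0$ there is $\delta>0$ such that $|A|,|B|\le|G|^\delta$ implies $|A^gB|\ge|B||A|^{1-\varepsilon}$ for some $g$. This was known for bounded rank.

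**Theorem A.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $G$ be simple, and let $A,B\subseteq G$ with $|A|\le|G|^\delta$ and $|B|=|G|^b$. Then for some $g\in G$,*
$$|A^gB|\ge|B|\,|A|^{\kappa(1-b)-\varepsilon},$$
*where $\kappa=1/2$ if $G$ is alternating and $\kappa=1$ otherwise.*

There is no restriction on $B$. Section 7 shows that the exponent $1-b$ is optimal for every $b$, and that $\kappa=1/2$ cannot be increased for alternating groups. Thus **the Fast Growth Conjecture is true for groups of Lie type and false for alternating groups.**

Theorem A also proves **the Asymmetric Growth Conjecture.** If $|G|^\delta\ge2$, apply it to a subset of $A$ of size $\min(|A|,\lfloor|G|^\delta\rfloor)\ge|A|^{\delta/2}$. For the finitely many other groups it suffices to find $g$ with $|AgB|>|B|$, assuming $|A|\ge2$ and $B\ne G$. If there were none, $B$ would be invariant under left multiplication by a nontrivial normal subgroup.

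The original theorem of [LSS] holds for arbitrary subsets of all simple groups.

**Theorem B.** *For every $\varepsilon>0$ there is $\delta>0$ such that any subsets $A,B$ of a simple group $G$ with $|A|,|B|\le|G|^\delta$ satisfy $|A^gB|\ge(|A||B|)^{1-\varepsilon}$ for some $g\in G$.*

In particular the exponent $3/2-\varepsilon$ of [GLPS] improves to the optimal $2-\varepsilon$.

### Characters and random walks

Larsen and Tiep [LT] proved that there is an absolute constant $c>0$ such that
$$|\chi(x)|\le\chi(1)^{1-c\log|x^G|/\log|G|}\tag{1}$$
for all simple $G$ of Lie type, all $x\in G$ and all $\chi\in\operatorname{Irr}(G)$. Sharp exponents were known for special kinds of elements, notably from [BLST], where the bounds carry a factor depending on the rank. We determine the optimal bound for all small classes, uniformly in the rank and the field.

**Theorem C.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $G$ be simple of Lie type, let $|x^G|\le|G|^\delta$, and let $\chi\in\operatorname{Irr}(G)$ with $\chi(1)^2=|G|^\beta$. Then*
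$$\frac{|\chi(x)|}{\chi(1)}\le|x^G|^{-(1-\varepsilon)(1-\sqrt{1-\beta})/2}.$$
*In particular, (1) holds for these $x$ with $c=\frac12-\varepsilon$.*

The exponent is optimal for every $\beta\in(0,1)$, and so is the constant $\frac12$.

The random walk generated by a class $C$ in a simple group of Lie type has mixing time of order $\log|G|/\log|C|$ [LT]. Hildebrand [Hi] proved cutoff for transvections in $\mathrm{SL}_n(q)$. For symmetric groups, see [DS, OTT]. We obtain cutoff whenever the mixing time diverges.

**Theorem D.** *Let $C$ run through a sequence of nontrivial classes in simple groups $G$ of Lie type, with $t=2\log|G|/\log|C|\to\infty$. Fix $\varepsilon>0$. The total variation distance from uniform of a product of $k$ independent uniform elements of $C$ tends to $1$ if $k\le(1-\varepsilon)t$, and to $0$ if $k\ge(1+\varepsilon)t$.*

We do not determine the optimal bounds when $A$ or $x^G$ is large. For alternating groups, the exponent in Theorem A is shown to be optimal only as $b\to0$.

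### Methods

For classical groups, everything rests on one elementary estimate for the change in rank under multiplication by a random conjugate (Lemma 3.1). For alternating groups we use entropy, and estimate how well $x$ can be decoded from $xgy$.

Several ideas are borrowed. The second moment over conjugates is from [GLPS, Li]. Deducing character bounds from random walks and [GLT] is the strategy of [LT]. The Plünnecke-type step follows [GPSS, DMP], in the entropy form of [KV]. The cores in Lemma 6.6 resemble the density-restoring partitions of [GPW].

## 2. Preliminaries

Besides the classification of finite simple groups and (1), we use four published results. Put $\zeta_G(t)=\sum_{\chi\in\operatorname{Irr}(G)}\chi(1)^{-t}$. For $x$ in a classical group, $\nu(x)$ is the codimension of the largest eigenspace of a lift of $x$, over the algebraic closure.

**(F1)** [LSS, Lemmas 2.3 and 3.3] For each $\sigma>0$ there is $\gamma>0$ such that, if $G$ is simple of Lie type and $1<|x^G|\le|G|^\gamma$, then $G$ is classical, of dimension $n$ say, and $\nu(x)\le\sigma n$.

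**(F2)** [GLT, Theorem 1.3] For each $\eta>0$ there is $\gamma>0$ such that, in a simple classical group, $|C_G(y)|\le|G|^\gamma$ implies $|\chi(y)|\le\chi(1)^\eta$ for all $\chi\in\operatorname{Irr}(G)$.

**(F3)** [LiS] For simple groups of Lie type, $\zeta_G(2)$ is bounded. For fixed $t>0$, $\zeta_G(t)\to1$ as the rank tends to infinity. Hence, as the rank grows, $G$ has $|G|^{o(1)}$ classes and its least nontrivial character degree tends to infinity.

**(F4)** [LaS] If $w\in\operatorname{Sym}_r$ has no fixed points, then $|\chi(w)|\le\chi(1)^{1/2+o(1)}$ for all irreducible $\chi$, uniformly as $r\to\infty$.

For a class $C$ of any finite group $G$, let
$$T_Cf(y)=\tfrac12\,\mathbb E_{x\in C}\big(f(xy)+f(x^{-1}y)\big).$$
Use the counting inner product. Let $\rho_B(C)$ be the maximum of $\langle f,T_Cf\rangle=\mathbb E_{x\in C}\sum_yf(y)f(xy)$ over real unit vectors $f$ supported on $B$. In particular,
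$$\Pr_{x\in C,\,y\in B}[xy\in B]\le\rho_B(C).$$
Also $\rho_B(C)\le\min(1,|B|/|C|)$.

**Lemma 2.1.**

1. *If $\Phi\ge0$, $\Phi(1)=1$ and $T_C\Phi\le\lambda\Phi+\mu$ pointwise, with $\lambda,\mu\ge0$, then $\rho_B(C)\le\lambda+\mu|B|$.*
2. *If $0<c\le1$ and $|\chi(x)|\le\chi(1)^{1-c}$ for $x\in C$ and all irreducible $\chi$, then $\rho_B(C)\le(\zeta_G(2)|B|/|G|)^{c/4}$.*

*Proof.* (1) By Perron–Frobenius there is a nonzero $f\ge0$, supported on $B$, with $T_Cf\ge\rho_B(C)f$. After scaling $f$ and translating $B$ on the right, we may assume $\max f=f(1)=1$. Then $\langle f,\Phi\rangle\ge1$, and
$$\rho_B(C)\langle f,\Phi\rangle\le\langle f,T_C\Phi\rangle\le\lambda\langle f,\Phi\rangle+\mu|B|.$$

(2) Let $f$ be a real unit vector supported on $B$. The squared norms $p_\chi$ of its isotypic components sum to $1$, and
$$p_\chi=\frac{\chi(1)}{|G|}\sum_{y,z}f(y)f(z)\chi(y^{-1}z)\le\chi(1)^2\frac{|B|}{|G|}.$$
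By Jensen's inequality, $\langle f,T_Cf\rangle\le\sum p_\chi\chi(1)^{-c}\le\big(\sum p_\chi\chi(1)^{-4}\big)^{c/4}$. ∎

## 3. Rank estimates in classical groups

Let $G$ be a simple classical group with natural module $V=F^n$. Let $\Gamma$ be $\mathrm{GL}(V)$ in the linear case and the full isometry group otherwise. We treat $\Omega_{2m+1}(2^f)$ as symplectic, so the associated sesquilinear form is nondegenerate. Then $G$ is a normal subgroup of $\Gamma$ modulo scalars.

Put $Q=|F|$ in the linear case and $Q=|F|^{1/2}$ otherwise. Then
$$Q\ge\sqrt2,\qquad|\Gamma|/|G|=Q^{O(1)},\qquad|G|=Q^{n^2+O(n)}.$$
Implied constants in this section are absolute.

For $y\in G$, let $R(y)$ be the minimum of $\operatorname{rk}(\hat y-1)$ over lifts $\hat y\in\Gamma$. This function is subadditive, is invariant under conjugation and inversion, and vanishes only at $1$.

If $\nu(y)<n/2$, then $R(y)=\nu(y)$. Indeed, the dominant eigenvalue is unique, so lies in $F$. When there is a form, its eigenspace is not totally isotropic, so the eigenvalue is a scalar of $\Gamma$.

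**Lemma 3.1.** *Let $C$ be a class on which $R=s\ge1$. For $y\in G$ and $0\le i\le2s$,*
$$\Pr_{x\in C}\big[R(xy)=R(y)+s-i\big]\le Q^{-i(n-R(y))+O(s^2)}.$$

*Proof.* Fix a lift $\hat x_0$ of an element of $C$ with $\operatorname{rk}(\hat x_0-1)=s$, and put $\hat x=h\hat x_0h^{-1}$. At the cost of a factor $|\Gamma|/|G|$, we may take $h$ uniform in $\Gamma$, fix one lift $\hat y$, and bound the probability that
$$\operatorname{rk}(\hat x\hat y-1)=R(y)+s-i.$$
Put $r=\operatorname{rk}(\hat y-1)$. The event forces $R(y)\le r\le R(y)+2s$.

Let $c$ be the dimension of the intersection of the images of $\hat x-1$ and $\hat y-1$. Define $d$ likewise for their row spaces. The map $\hat y-\hat x^{-1}$ factors as
$$V\longrightarrow\operatorname{im}(\hat y-1)\oplus\operatorname{im}(\hat x^{-1}-1)\longrightarrow V.$$
The first map has rank $r+s-d$, and the second has kernel of dimension $c$. So $\operatorname{rk}(\hat x\hat y-1)\ge r+s-c-d$, and the event forces $c+d\ge i$. It therefore suffices to show that each given pair $c,d\le s$ has probability at most
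$$Q^{-(c+d)(n-r)+O(s^2)}.\tag{2}$$

*Linear case.* The element $h$ must carry some tuple $(v_1,\dots,v_c,f_1,\dots,f_d)$ of independent vectors and independent covectors from the image and row space of $\hat x_0-1$ into those of $\hat y-1$. There are at most $Q^{s(c+d)}$ source tuples and $Q^{r(c+d)}$ targets.

We bound the size of the $\Gamma$-orbit of a tuple from below, one entry at a time. Each $v_j$ has at least $Q^{n-1}$ images under the stabilizer of the earlier entries. For $f_j$, choose $z$ with $f_j(z)=1$ and $f_l(z)=0$ for $l<j$. If a covector $\phi$ kills $z,v_1,\dots,v_c$, then the transvection $v\mapsto v-\phi(v)z$ fixes the earlier entries and sends $f_j$ to $f_j+\phi$. So the orbit has size at least $Q^{(c+d)(n-s-1)}$, and (2) follows.

*Isometry case.* An isometry $u$ has $\ker(u-1)=\operatorname{im}(u-1)^\perp$, so $c=d$. Consider independent tuples $(v_1,\dots,v_c)$ in the image of $\hat x_0-1$. There are at most $|F|^{sc}$ of them, and at most $|F|^{rc}$ targets.

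A given tuple lies in a nondegenerate subspace $U$ of dimension at most $2c$. The space $U^\perp$ has at least $|F|^{n-2c-2}$ singular vectors $z$, counting $0$. By Witt's theorem, for each such $z$ there is an isometry fixing $v_1,\dots,v_{j-1}$ and sending $v_j$ to $v_j+z$. So the orbit has size at least $|F|^{c(n-2c-2)}$. Since $|F|=Q^2$, this gives (2). ∎

Take $y\in C^{-1}$ and $i=2s$ to obtain the first inequality in
$$Q^{2ns-O(s^2)}\le|C|\le\#\{y:R(y)=s\}\le Q^{2ns+O(s^2)}.\tag{3}$$
For the last inequality, there are at most $|F|^{2ns}$ matrices of rank $s$. In the isometry case, $\hat y-1$ is determined by its image $W$ and a map $V/W^\perp\to W$, which gives at most $|F|^{ns+s^2}$ choices.

**Proposition 3.2.** *If $R=s\ge1$ on $C$ and $|B|=|G|^b$, then $\rho_B(C)\le Q^{-(1-b)ns+O(s^2)}$.*

*Proof.* Write $|B|=Q^{nl}$, so that $l=bn+O(1)$, and put $k=l+3s$. If $k>n$ the bound is trivial. Otherwise define
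$$\varphi(r)=r(n+k-r),\qquad\Phi(y)=Q^{-\varphi(R(y))}.$$

Suppose $r=R(y)\le k$. We have $\varphi(r+s-i)-\varphi(r)=(s-i)(n+k-2r)-(s-i)^2$. Lemma 3.1, applied to $C$ and $C^{-1}$, gives
$$\frac{T_C\Phi(y)}{\Phi(y)}\le\sum_{i=0}^{2s}Q^{-s(n+k-2r)+i(k-r)+O(s^2)}\le Q^{-s(n-k)+O(s^2)}.$$

Suppose $r>k$. Then $\varphi(r)-nk=(r-k)(n-r)\ge0$. Since $|\varphi'|\le2n$ on $[0,n]$,
$$T_C\Phi(y)\le Q^{-nk+2ns}=Q^{-ns}/|B|.$$
Now apply Lemma 2.1(1). ∎

**Proposition 3.3.** *Let $x_1,\dots,x_m$ be independent, each uniform in some class on which $R=s\ge1$. For an absolute constant $K$ and all $y\in G$,*
$$\Pr[x_m\cdots x_1=y]\le Q^{-n^2+(n-t)_+^2+Kms^2},\qquad t=\frac{ms+R(y)}2.$$

*Proof.* Call the probability $p_m(y)$ and induct on $m$, the case $m=0$ being clear. We may assume $R(y)\le ms$, so $t\ge R(y)$. We have $p_m(y)=\mathbb E\,p_{m-1}(x_m^{-1}y)$.

If $R(x_m^{-1}y)=R(y)+s-i$, the parameter for $p_{m-1}$ is $t-i/2$, and
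$$(n-t+i/2)_+^2\le(n-t)_+^2+i(n-R(y))+s^2.$$
By Lemma 3.1, the probability of this value of $i$ cancels the middle term. Summing over $0\le i\le2s$ completes the induction if $K$ is large enough. ∎

## 4. Growth in groups of Lie type

We prove Theorem A for groups of Lie type, with $3\varepsilon$ in place of $\varepsilon$. Theorem B for these groups follows at once.

We may assume $|A|\ge2$ and $\theta:=1-b-3\varepsilon>0$. Then $|G|\ge2^{1/\delta}$ is as large as we wish, which also disposes of the sporadic groups. Here $o(1)$ refers to $|G|\to\infty$.

Let $E(g)$ count the solutions of $agy=a'gy'$ with $a,a'\in A$ and $y,y'\in B$. By Cauchy–Schwarz, $|AgB|\ge|A|^2|B|^2/E(g)$. Let $N(C)$ count the pairs $(a,a')$ with $a'^{-1}a\in C$. The equation says $y'=(a'^{-1}a)^gy$, so
$$\mathbb E_gE(g)\le|A||B|\,\Sigma,\qquad\Sigma=\frac1{|A|}\sum_CN(C)\rho_B(C).$$
It suffices to prove $\Sigma\le|A|^{1-\theta}$. The identity class contributes $1$.

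Choose $\sigma<1/2$ small in terms of $\varepsilon$. Call a nontrivial class *short* if $G$ is classical and $R\le\sigma n$ on it. By (F1), every other nontrivial class has size greater than $|G|^\gamma$, where $\gamma=\gamma(\varepsilon)>0$. For such classes, (1), (F3) and Lemma 2.1(2) give $\rho_B(C)=O(|G|^{-\gamma'})$ with $\gamma'=\gamma'(\varepsilon)>0$. If $\delta\le\gamma'/2$, they contribute $O(|A||G|^{-\gamma'})=o(1)$ in total.

Now fix $1\le s\le\sigma n$ and assume $\delta\le\varepsilon/2$. We have $N(C)\le|A||C|\rho_{A^{-1}}(C)$. By (3), Proposition 3.2 and the choice of $\sigma$,
$$\frac1{|A|}\sum_{C:\,R=s}N(C)\le\min\big(|A|,Q^{(1+\varepsilon)ns}\big)\le|A|^{1-\theta}Q^{(\theta+\varepsilon)ns}.$$
Each of these classes also has $\rho_B(C)\le Q^{-(\theta+2\varepsilon)ns}$, by Proposition 3.2. Since $Q^n\to\infty$ with $|G|$,
$$\Sigma\le1+o(1)+|A|^{1-\theta}\sum_{s\ge1}Q^{-\varepsilon ns}=1+o(1)|A|^{1-\theta}.$$
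This is at most $|A|^{1-\theta}$ for large $G$, because $|A|^{1-\theta}\ge2^{3\varepsilon}$. ∎

## 5. Character bounds and cutoff

### Proof of Theorem C

Assume $x\ne1$ and $\chi\ne1$. By (F1), taking $\delta$ small ensures that $G$ is classical and that $\sigma=s/n$ is as small as we wish, where $s=R(x)$. In particular $n\ge1/\sigma$ is large. Put $C=x^G$ and $\lambda=|\chi(x)|/\chi(1)$. By (3),
$$\log_Q|C|=2ns(1+O(\sigma)).\tag{4}$$

Let $\mu_k$ be the law of a product of $k$ independent uniform elements of $C$. Apply Proposition 3.3 at $y=1$, with $k$ factors from $C$ and $k$ from $C^{-1}$. Together with Plancherel's formula, this gives
$$\chi(1)^2\lambda^{2k}\le|G|\sum_y\mu_k(y)^2\le Q^{(n-ks)_+^2+O(ns)}\qquad(ks\le2n).\tag{5}$$

Let $\eta$ be small in terms of $\varepsilon$. Take $\gamma$ from (F2), and put $\beta_0=\min(\eta,\gamma/2)$.

*Case $\beta\ge\beta_0$.* Put $z=\sqrt{1-\beta}$, and choose $k$ so that $\tau=k\sigma$ lies in $[z+\sqrt\sigma,z+2\sqrt\sigma]$. By (5),
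$$2k\log_Q\lambda\le n^2\big(z^2-2\tau+\tau^2+O(\sigma)\big).$$
Since $z\le\tau$ and $\tau\ge\sqrt\sigma$, division by $2k=2\tau n/s$ gives
$$\log_Q\lambda\le-ns\big(1-z-O(\sqrt\sigma)\big).$$
As $1-z\ge\beta_0/2$, the theorem follows from (4) when $\sigma$ is small.

*Case $\beta<\beta_0$.* Take $k=\lceil n/s\rceil$, and let $\mathcal B=\{y:|C_G(y)|>|G|^\gamma\}$. By (F3), $|\mathcal B|\le|G|^{1-\gamma+o(1)}$. Cauchy–Schwarz and (5) give
$$\mu_k(\mathcal B)\le|G|^{-\gamma/2+O(\sigma)+o(1)}\le|G|^{-\gamma/4}\le\chi(1)^{-1}.$$
By Schur's lemma and (F2),
$$\lambda^k=\Big|\sum_y\mu_k(y)\frac{\chi(y)}{\chi(1)}\Big|\le\chi(1)^{\eta-1}+\chi(1)^{-1}\le\chi(1)^{2\eta-1},$$
since $\chi(1)$ is large. Hence $\log_Q\lambda\le-(1-2\eta-O(\sigma))\,ns\beta/2$. Now use (4) and the inequality $\beta/2\ge(1-\beta)(1-\sqrt{1-\beta})$, recalling that $\beta<\eta$.

The last assertion of the theorem follows from $1-\sqrt{1-\beta}\ge\beta/2$. ∎

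### Proof of Theorem D

By (F1) and (4), the groups are eventually classical, $s/n\to0$, and $t\sim n/s$. Theorem C gives $|\chi(x)|/\chi(1)\le\chi(1)^{-(1-o(1))/t}$ for $x\in C$, uniformly in $\chi$. If $k\ge(1+\varepsilon)t$, then Cauchy–Schwarz and Plancherel, as in [DS], together with (F3) give
$$4\|\mu_k-\mathrm{unif}\|_{TV}^2\le\sum_{\chi\ne1}\chi(1)^2\Big|\frac{\chi(x)}{\chi(1)}\Big|^{2k}\le\zeta_G(\varepsilon)-1\longrightarrow0.$$

If $k\le(1-\varepsilon)t$, then $\mu_k$ is eventually supported on $\{R\le(1-\varepsilon/2)n\}$. By Witt's theorem, $\Gamma$ has at most $|F|+1$ orbits on $V$, so its elements fix at most $|F|+1$ vectors on average. By Markov's inequality the support has size at most $|\Gamma|(|F|+1)|F|^{-\varepsilon n/2}=o(|G|)$. ∎

## 6. Growth in alternating groups

Let $G=\operatorname{Alt}_n$ act on the left on $[n]=\{1,\dots,n\}$, with $n$ large, and put $\Lambda=\log n$. Now $o(1)$ refers to $n\to\infty$ with the parameters $\varepsilon,\eta,\delta$ fixed, uniformly in all sets and random variables. We write $\operatorname{supp}w$ for the set of points moved by $w$.

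If $w\ne1$ moves $r$ points, its centralizer in $\operatorname{Sym}_r$ has order at most $r^{r/2}$. Therefore
$$|w^G|\ge\tfrac12(n/e)^rn^{-r/2}\ge n^{r/3}.\tag{6}$$

We use standard properties of Shannon entropy $H$ and mutual information $I$ [CT], including these two.

* **Gibbs' inequality.** $H(\xi\mid\omega)\le\mathbb E\log(1/P_\omega(\xi))$ for any family of probability distributions $P_\omega$.
* **Han's inequality.** If a random function is read in an independent uniformly random order, the conditional entropies of the successive values are nonincreasing. In particular, its restriction to a uniformly random fraction $p$ of its domain carries, on average, at least a fraction $p$ of its entropy.

For independent random $X,Y,g\in G$ with $g$ uniform, put
$$Z=XgY,\qquad\operatorname{loss}(X,Y)=H(X\mid Z,g).$$
Then
$$H(Z\mid g)=H(Y)+I(X;Z\mid g)=H(X)+H(Y)-\operatorname{loss}(X,Y).\tag{7}$$

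### 6.1. Decoding one point at a time

We need a slightly more general setting. Fix $L,M\subseteq[n]$ of size $\ell$ and an ordering $a_1,\dots,a_\ell$ of $M$. Let $X,Y,g$ be independent, with $g$ uniform among the even permutations satisfying $gL=M$, and let $Z=XgY$. Put
$$a_i'=g^{-1}a_i,\qquad\xi_i=Xa_i,\qquad\xi_i'=Y^{-1}a_i',$$
so that $Z\xi_i'=\xi_i$. Define
$$h_i=H(\xi_i\mid\xi_{<i}),\qquad h_i'=H(\xi_i'\mid a'_{\le i},\xi'_{<i}).$$
Any $\ell-2$ of the $a_i'$ form a uniform tuple of distinct points of $L$. So Han's inequality gives
$$ih_i'\le h_1'+\dots+h_i'\le H(Y^{-1}|_L)\qquad(i\le\ell-2).\tag{8}$$

Let $P_i,P_i'$ be the conditional distributions on $[n]$ that define $h_i,h_i'$. We allow either to be *smoothed*, that is, replaced by its average with the uniform distribution on $[n]$. The variables
$$u_i=1/P_i(\xi_i),\qquad v_i=1/P_i'(\xi_i')$$
are independent and at least $1$. Without smoothing, $\mathbb E\log u_i=h_i$ and $\mathbb Eu_i\le n$. With smoothing, $\mathbb E\log u_i\le h_i+1$ and $u_i\le2n$. The same holds for $v_i$ and $h_i'$.

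**Lemma 6.1.** *For $i\le\ell-3$, writing $X(M)$ for the image set,*
$$H(\xi_i\mid Z,g,X(M),\xi_{<i})\le\mathbb E\log\Big(1+\frac{(u_i-1)(v_i-1)}{\ell-i}\Big).$$

*Proof.* The conditioning determines $P_i$, $P_i'$ and the unordered set of pairs $\{(\xi_j,\xi_j'):j\ge i\}$. Give each pair probability proportional to $P_i(\xi_j)P_i'(\xi_j')$. By Gibbs' inequality the entropy is at most
$$\mathbb E\log\Big(1+u_iv_i\sum_{j>i}P_i(\xi_j)P_i'(\xi_j')\Big).$$
Condition on $X,Y,a'_{\le i}$. Each $a_j'$ with $j>i$ is then uniform on the remaining $\ell-i$ points of $L$. So the sum has conditional mean at most $(1-1/u_i)(1-1/v_i)/(\ell-i)$. Apply Jensen's inequality. ∎

In Lemmas 6.2–6.4 we take $L=M=[n]$ and average over an independent uniformly random ordering. The averaged $h_i$ are nonincreasing and sum to $H(X)$. The variables $u_i,v_i$ remain independent, because the law of $v_i$ does not depend on the ordering. Let $X'$ be a conditionally independent copy of $X$ given $(Z,g)$.

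**Lemma 6.2.** *Suppose $\mathbb E|\operatorname{supp}(X^{-1}X')|\le\Delta$, where $\Delta\ge1/n$. If $\eta,\eta'\in(0,\frac12)$ and $\eta'n\ge3$, then*
$$\operatorname{loss}(X,Y)\le4\eta\Delta\Lambda+2\eta'H(X)+\sum_{\eta n<i\le(1-\eta')n}\mathbb E\log\Big(1+\frac{(u_i-1)(v_i-1)}{\eta'n}\Big).$$

*Proof.* Expand the loss by the chain rule. The guess $X'a_i$ for $\xi_i$ is wrong with probability $p\le\Delta/n$. By Fano's inequality, each of the first $\lfloor\eta n\rfloor$ terms is at most $p\log(en/p)\le4\Delta\Lambda/n$.

Each term with $i>(1-\eta')n$ is at most $h_i$, and these sum to at most $2\eta'H(X)$ by monotonicity. Use Lemma 6.1 for the rest. ∎

### 6.2. Small sets

**Lemma 6.3.** *If $H(X),H(Y)\le K$ and $K\ge\log2$, then*
$$\operatorname{loss}(X,Y)=O(K)\Big(\sqrt{\frac K{n\Lambda}}+\frac{\log\Lambda}\Lambda\Big).$$

*Proof.* Define $Y'$ by $X'gY'=Z$, so that $Y'$ has the law of $Y$. Put $w=X^{-1}X'$. Since $g^{-1}wg=YY'^{-1}$, the variables $X,Y,X',Y'$ confine $g$ to a coset of $C_G(w)$. As $g$ is independent of $(X,Y)$,
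$$\mathbb E\log|w^G|\le I(g;X,Y,X',Y')\le H(X')+H(Y')\le2K.$$
By (6) we may take $\Delta=6K/\Lambda$ in Lemma 6.2.

Put $\eta=\eta'=\sqrt{K/(n\Lambda)}+1/\Lambda$. We may assume $\eta<\frac12$, since the loss is at most $K$. The first two terms in Lemma 6.2 are $O(\eta K)$.

Use no smoothing. Drop the index $i$, and put $p=\log u$, $q=\log v$ and $N=\eta n\ge n/\Lambda$. We claim that
$$\log\Big(1+\frac{(u-1)(v-1)}N\Big)\le\frac{3pq}\Lambda+\frac{3(p+q)\log(1+\Lambda^2)}\Lambda+\frac{uq+vp}{n\Lambda}.$$
Note that $u-1\le up$ and $v-1\le vq$. If $p,q\le\Lambda/3$, the left side is at most $n^{2/3}pq/N\le3pq/\Lambda$. If $p>\Lambda/3$, it is at most
$$q+\log\Big(1+\frac{uq}N\Big)\le q+\log(1+\Lambda^2)+\frac{uq}{N\Lambda^2},$$
which suffices because $3p/\Lambda>1$. The case $q>\Lambda/3$ is symmetric.

By independence, the $i$th summand in Lemma 6.2 is thus at most $3h_ih_i'/\Lambda+O((h_i+h_i')\log\Lambda/\Lambda)$. By (8), $h_i'\le K/(\eta n)\le\eta\Lambda$. Summing over $i$ proves the lemma. ∎

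**Proof of Theorem B for alternating groups.** Assume $|A||B|\ge2$. Take $X,Y$ uniform on $A,B$, and $K=\log(|A||B|)\le2\delta n\Lambda$. Small $\delta$ forces $n$ to be large, so Lemma 6.3 gives $\operatorname{loss}(X,Y)\le\varepsilon K$. By (7), $\max_g\log|AgB|\ge H(Z\mid g)\ge(1-\varepsilon)K$. ∎

The next lemma handles sets of very different sizes, and is the source of the constant $\frac12$.

**Lemma 6.4.** *Let $X$ be uniform on $A$, with $|A|\ge2$, and let $Y$ take values in $B$. If $|A|,|B|\le e^{n/\Lambda^2}$, then $\operatorname{loss}(X,Y)\le(\frac12+o(1))\log|A|$.*

*Proof.* We first show that a class $C$ of elements moving $r$ points satisfies
$$\rho_B(C)\le e^{-r/2}+|B|e^{-n/40}.\tag{9}$$
For $r>n/40$, use (6) and $\rho_B(C)\le|B|/|C|$. For $r\le n/40$, put $\Phi(y)=e^{-|\operatorname{supp}y|}$. If $|\operatorname{supp}y|>n/20$, then $T_C\Phi(y)\le e^{-n/40}$. Otherwise,
$$\frac{T_C\Phi(y)}{\Phi(y)}\le e^{-r}\,\mathbb E_{x\in C}\,e^{2|\operatorname{supp}x\cap\operatorname{supp}y|}\le e^{-r}\Big(1+(e^2-1)\frac rn\Big)^{n/20}\le e^{-r/2}.$$
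Here we used $\Pr[J\subseteq\operatorname{supp}x]\le(r/n)^{|J|}$. Lemma 2.1(1) gives (9).

Let $f(y)=\Pr[Y=y]^{1/2}$ and $p_x(z)=f(g^{-1}x^{-1}z)^2$. For distinct $x,x'\in A$, Bayes' rule gives
$$\Pr[X'=x'\mid X=x]\le\mathbb E_g\sum_z\frac{p_x(z)p_{x'}(z)}{p_x(z)+p_{x'}(z)}\le\mathbb E_g\sum_z\sqrt{p_x(z)p_{x'}(z)}\le\rho_B\big((x'^{-1}x)^G\big).$$
So $X^{-1}X'$ moves at least $r$ points with probability at most $|A|(e^{-r/2}+|B|e^{-n/40})$. We may therefore take $\Delta=O(\log|A|)$.

Fix a small $\varepsilon>0$. Apply Lemma 6.2 with $\eta=\Lambda^{-2}$ and $\eta'=\varepsilon$, smoothing only $P_i'$. Its first two terms total $(2\varepsilon+o(1))\log|A|$.

For $i$ in the sum, (8) gives $h_i'\le1$. Hence $\Pr[v_i>n^\varepsilon]\le2/(\varepsilon\Lambda)$. Since $v_i\le2n$, the logarithm in the sum never exceeds $(2/\varepsilon)\log u_i$. By independence, the event $v_i>n^\varepsilon$ contributes $o(1)h_i$.

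Outside this event the logarithm is at most $\psi(\log u_i)$, where
$$\psi(t)=\log\big(1+n^{2\varepsilon-1}(e^t-1)\big).$$
This function is convex and $1$-Lipschitz, with $\psi(0)=0$. At $t_0=(2+\varepsilon)\Lambda$ we have $\psi(t_0)\le(1+3\varepsilon)\Lambda+1\le(\frac12+2\varepsilon)t_0$. Hence
$$\psi(t)\le(\tfrac12+2\varepsilon)t+e^{t-t_0}\qquad(t\ge0).$$
As $\mathbb Eu_i\le n$, we get $\mathbb E\psi(\log u_i)\le(\frac12+2\varepsilon)h_i+n^{-1-\varepsilon}$. The total loss is at most $(\frac12+4\varepsilon+o(1))\log|A|$, and $\varepsilon$ was arbitrary. ∎

Let $X_1,X_2,\dots$ be uniform on $A$ and $g_1,g_2,\dots$ uniform on $G$, all independent. Put
$$W_1=X_1,\qquad W_j=X_jg_jW_{j-1},\qquad E_j=H(W_j\mid g_2,\dots,g_j).$$

**Lemma 6.5.** *Fix $0<\delta<1$, and suppose $\alpha=\log|A|$ lies in $[\log2,\delta n\Lambda]$. Let $m$ be the power of $2$ with $\delta n\Lambda/2<m\alpha\le\delta n\Lambda$. Then*
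$$E_m\ge\big(\tfrac12-O(\sqrt\delta)-o(1)\big)m\alpha.$$

*Proof.* Let $m_0$ be the largest power of $2$ with $m_0\alpha\le n/\Lambda^2$, or $m_0=1$ if there is none. Given the $g_i$, the variable $W_j$ takes at most $e^{j\alpha}$ values. So (7) and Lemma 6.4 give $E_{j+1}\ge E_j+(\frac12-o(1))\alpha$ for $j<m_0$. Hence $E_{m_0}\ge(\frac12-o(1))m_0\alpha$.

Next, $W_{2j}=W_j'g_{j+1}W_j$, where $W_j'$ is an independent copy of $W_j$. Condition on all the $g_i$ except $g_{j+1}$, and apply Lemma 6.3 with $K=j\alpha$:
$$\frac{E_{2j}}{2j\alpha}\ge\frac{E_j}{j\alpha}-O\Big(\sqrt{\frac{j\alpha}{n\Lambda}}+\frac{\log\Lambda}\Lambda\Big).$$
It takes $O(\log\Lambda)$ doublings to pass from $m_0$ to $m$. The errors sum to $O(\sqrt\delta+(\log\Lambda)^2/\Lambda)$. ∎

### 6.3. Growth against an arbitrary set

From now on, entropy errors of size $O(n)$ are negligible. We can therefore afford to reveal a bounded number of subsets of $[n]$.

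**Lemma 6.6.** *Fix $0<\eta<\frac12$ and $0<\delta\le\eta^3$. Suppose $X$ takes each of its values with probability at least $n^{-\delta n}$, and $Y$ is uniform on a set $B$ of size $|G|^b$. Then*
$$I(X;Z\mid g)\ge(1-b)H(X)-(15\eta\delta+o(1))n\Lambda.$$

*Proof.* **Step 1: cores.** For a value $w$ of a random permutation $W$, put $\iota_D(w)=-\log\Pr[W|_D=w|_D]$. Define the *$\tau$-core* of $w$ in a set $M$ to be the subset $D\subseteq M$ minimizing $\iota_D(w)-\tau\Lambda|D|$, with ties broken by a fixed rule. It has two properties.

* **(a)** $\iota_D(w)+\tau\Lambda|M\setminus D|\le\iota_M(w)$.
* **(b)** For $S\subseteq D$, the values $w$ with core $D$ and a prescribed restriction to $D\setminus S$ have at most $n^{\tau|S|}$ distinct restrictions to $D$.

For (a), compare $D$ with $M$. For (b), comparison with $D\setminus S$ shows that each such restriction has conditional probability at least $n^{-\tau|S|}$.

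Let $L=L(Y)$ be the $(1-\eta)$-core of $Y^{-1}$ in $[n]$. Let $M=gL$, and let $D$ be the $\eta^2$-core of $X$ in $M$. Put $\Omega=(L,M,D)$, so that $H(\Omega)=O(n)$. By (a),
$$|M\setminus D|\le\delta n/\eta^2\le\eta n.$$

For each value of $L$, let $H_L$ be the entropy of $Y^{-1}|_L$ conditioned on that value. Gibbs' inequality and (a) give
$$\mathbb E\big[H_L+(1-\eta)\Lambda(n-|L|)\big]\le\log|B|\le bn\Lambda.$$
Therefore
$$\mathbb E\Big[\frac{|L|}n-\frac{H_L}{n\Lambda}\Big]\ge1-b-\eta.\tag{10}$$

**Step 2: decoding $X$ on $D$.** Call a value $x'$ of $X$ a *candidate* if $y'=g^{-1}x'^{-1}Z$ lies in $B$ and $L(y')=L$. The true value is a candidate. Put $t=13\delta n/\eta$. We claim that, with probability $1-o(1)$, every candidate differs from $X$ at fewer than $t$ points of $M$.

Fix $X=x$ and another value $x'$. Put $w=(x'^{-1}x)^g$ and $S=\operatorname{supp}w$. Then $y'=wY$, and $x,x'$ differ at exactly $|S\cap L|$ points of $M$. At the cost of a factor $2$, take $g$ uniform in $\operatorname{Sym}_n$.

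Condition on $S$, on $L$ with $|S\cap L|\ge t$, and on the coset $\operatorname{Sym}(S)Y$. Now $w$ is uniform in a fixed-point-free class of $\operatorname{Sym}(S)$. Independently, $Y$ is uniform on the set $\mathcal F$ of elements $y\in B$ in this coset with $L(y)=L$. Moreover, $x'$ is a candidate exactly when $wY\in\mathcal F$.

The inverses of the elements of $\mathcal F$ agree outside $S$. So (b) gives
$$|\mathcal F|\le n^{(1-\eta)|S\cap L|+|S\setminus L|}\le n^{|S|-\eta t}\le e^nn^{-\eta t}\,|S|!.$$
As $|S|\ge t\to\infty$, (F4) lets us apply Lemma 2.1(2) in $\operatorname{Sym}(S)$, with $c=\frac13$, to a translate of $\mathcal F$. Using $\zeta_{\operatorname{Sym}(S)}(2)\le2^n$, we get
$$\Pr[wY\in\mathcal F]\le\big((2e)^nn^{-13\delta n}\big)^{1/12}.$$
There are at most $n^{\delta n}$ choices of $x'$, so the claim follows from the union bound.

Choose one candidate as a function of $(Z,g,L)$. When the conclusion of the claim holds, there are at most $2^n$ possibilities for the subset of $D$ on which it differs from $X$. By (b), each leaves at most $n^{\eta^2t}$ possibilities for $X|_D$. Hence
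$$H(X|_D\mid Z,g,\Omega)\le(13\eta\delta+o(1))n\Lambda.\tag{11}$$

**Step 3: decoding $X$ on $M\setminus D$.** Condition on a value $\omega$ of $\Omega$. This imposes separate conditions on $X$, $Y$ and $g$, so we are in the setting of §6.1. Order $M$ with $D$ first, and smooth both $P_i$ and $P_i'$.

For $|D|<i\le|L|-3$ we have $h_i'\le\Lambda$, and $|D|h_i'\le H_L$ by (8). Since $|L|-|D|\le\eta n$, it follows that $h_i'\le\theta_L\Lambda$, where
$$\theta_L=\min\Big(1,\frac{H_L/\Lambda+\eta n}{|L|}\Big),\qquad\theta_\emptyset=1.$$

For $p,q\in[0,\log2n]$ we have $(p+q-\log2n)_+\le pq/\log2n$. So, with $N=|L|-i$,
$$\log\Big(1+\frac{u_iv_i}N\Big)\le\log\frac{4n}N+\Big(\log\frac{u_iv_i}{2n}\Big)_+\le\log\frac{4n}N+\frac{\log u_i\,\log v_i}\Lambda.$$
The bound in Lemma 6.1 is thus at most $\theta_Lh_i+3+\log(4n/N)$. Now $\sum_{N\le n}\log(4n/N)=O(n)$. Revealing the set $X(M)$ and the last three values also costs $O(n)$. By the chain rule,
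$$H(X|_M\mid X|_D,Z,g,\Omega=\omega)\le\theta_L\,H(X|_M\mid\Omega=\omega)+O(n).\tag{12}$$

**Step 4: averaging.** Since $X$ and $g$ are independent given $\Omega$, inequalities (11) and (12) yield
$$I(X;Z\mid g,\Omega)\ge\mathbb E_\omega\big[(1-\theta_L)H(X|_M\mid\Omega=\omega)\big]-(13\eta\delta+o(1))n\Lambda.$$
Given $L$, the set $M$ is a uniform $|L|$-set independent of $X$. Conditioning further on $D$ costs $O(n)$. By Han's inequality, the average of $H(X|_M\mid\Omega=\omega)$ for a given $L$ is at least $(|L|/n)H(X)-O(n)$.

By (10), the expectation above is therefore at least $(1-b-2\eta)H(X)-O(n)$. Finally, $H(X)\le\delta n\Lambda$ and $I(X;Z\mid g)\ge I(X;Z\mid g,\Omega)-H(\Omega)$. ∎

### 6.4. Proof of Theorem A for alternating groups

Fix a small $\eta$, put $\delta=\eta^3$, and suppose $2\le|A|\le n^{\delta n}$. Define $\lambda$ by $\max_g|AgB|=e^\lambda|B|$. Keep the notation of Lemma 6.5, and let $Y$ be uniform on $B$, independent of everything else.

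Fix $g_1,\dots,g_m$. Put $U_0=1$ and $U_j=W_jg_1=X_jg_jU_{j-1}$. Since $X_j$ is independent of $U_{j-1}$,
$$H(U_jY)-H(U_{j-1}Y)=I(X_j;U_jY)\le I(X_j;U_jY\mid U_{j-1}).$$
The right side equals $H(X_jg_jU_{j-1}Y\mid U_{j-1})-H(Y)$, which is at most $\lambda$. Summing over $j$ and averaging over the $g_j$ gives
$$H(W_mg_1Y\mid g_1,\dots,g_m)-H(Y)\le m\lambda.$$

Given $g_2,\dots,g_m$, every value of $W_m$ has probability at least $|A|^{-m}\ge n^{-\delta n}$. So (7) and Lemma 6.6 give
$$m\lambda\ge(1-b)E_m-(15\eta\delta+o(1))n\Lambda.$$
By Lemma 6.5 and $m\alpha>\delta n\Lambda/2$,
$$\lambda\ge\Big(\frac{1-b}2-O(\eta)-o(1)\Big)\log|A|.$$
Choose $\eta$ small in terms of $\varepsilon$. Then choose the constant of Theorem A below $\eta^3$, and so small that $|A|\ge2$ forces $n$ to be sufficiently large. ∎

## 7. Sharpness

**Example 7.1 (the exponent $1-b$).** In $G=\mathrm{SL}_n(2)$, let $A$ be the subgroup of order $2^{n-1}$ consisting of $1$ and the transvections with a given centre. Let $B$ be the pointwise stabilizer of a subspace of codimension $l$. Then $|B|=2^{ln+O(1)}$, so $b=l/n+o(1)$. Every conjugate of $A$ meets $B$ in at least $2^{l-1}$ elements. Hence, for all $g$,
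$$|A^gB|\le2^{n-l}|B|=|B||A|^{1-b+o(1)}.$$

**Example 7.2 (alternating groups).** For even $t$, let $B_t\subseteq\operatorname{Alt}_n$ be the set of products of $t$ transpositions. Let $A=B_2$, a normal set of size $n^{4+o(1)}$.

The number $e_t$ of permutations of transposition length exactly $t$ is the $t$th elementary symmetric function of $1,\dots,n-1$. Thus $(t+1)e_{t+1}\le e_1e_t\le n^2e_t$, and
$$|AB_t|=|B_{t+2}|\le(1+n^4/t^2)|B_t|.$$
For $t\sim n/\log n$ we have $|B_t|\le n^{2t}=|G|^{o(1)}$, while
$$|A^gB_t|\le|B_t||A|^{1/2+o(1)}\quad\text{for all }g.$$
This disproves the Fast Growth Conjecture for alternating groups.

It also contradicts the alternating case of [DMP, Theorem 1.1], which asserts the exponent $1-\varepsilon$ when $A$ is normal. The upper bound on class sizes in Proposition 2.3 of the cited version fails for elements of bounded support, such as $3$-cycles. The Lie type case of that theorem is unaffected, and our proofs do not use it.

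**Example 7.3 (the character bound).** Let $x$ be a transvection in $G=\mathrm{GL}_n(2)$, so that $|x^G|=2^{2n+O(1)}$. Take a cuspidal character $\psi$ of $\mathrm{GL}_j(2)$, where $2\le j<n$. Let $\chi$ be parabolically induced from the character $\psi\otimes1$ of $\mathrm{GL}_j(2)\times\mathrm{GL}_{n-j}(2)$. By [Gr], $\chi$ is irreducible of degree $2^{nj-j^2/2+O(n)}$, and the character ratio of $\psi$ at a transvection is $-1/(2^{j-1}-1)$.

The value $\chi(x)$ is the sum of $\psi(x|_W)$ over the $x$-invariant $j$-spaces $W$. A proportion $(2^{n-j}-1)/(2^n-1)$ of all $j$-spaces are fixed pointwise. The other invariant ones contain the centre of $x$, so form a proportion at most $2^{j-n}$. Hence
$$\chi(x)/\chi(1)=2^{-j}+O(2^{-n}).$$
Given $\beta\in(0,1)$, let $j/n\to1-\sqrt{1-\beta}$. Then $\chi(1)^2=|G|^{\beta+o(1)}$, and the ratio is $|x^G|^{-(1-\sqrt{1-\beta})/2+o(1)}$. So Theorem C is optimal for each $\beta$. Letting $\beta\to0$ shows that no $c>\frac12$ is possible in (1).
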